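\documentclass{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\SR}{\mathrm{SR}}
\newcommand{\flex}{\mathrm{flex}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\bad}{\operatorname{bad}}

\title{The stability degree of $\ZZ^d$ is $d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Becker and Mosheiff proved that finitely generated abelian groups are polynomially stable in permutations, and placed the degree of $\ZZ^d$ between $d$ and an exponential function of $d$. We determine the stability rate up to a constant factor: it is $\Theta(\delta^{1/d})$ for every finitely generated abelian group of rank $d\ge2$. In particular, two permutations that commute up to an error $\delta$ are $O(\sqrt\delta)$-close to a commuting pair. In the flexible model, where points may be added, we show that the rate is $\Theta(\delta^{d/(3d-2)})$, so the degree stays below $3$ in every rank. Finally, we prove that every group of polynomial growth is polynomially stable.
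\end{abstract}

\section{Introduction}

Suppose that $d$ permutations of a finite set commute with each other on all but a $\delta$-fraction of the points. What fraction $f_d(\delta)$ of their entries may have to be changed to make them commute exactly? Arzhantseva and P\u{a}unescu \cite{AP} showed that $f_d(\delta)\to0$ as $\delta\to0$, uniformly in the size of the set. Becker and Mosheiff \cite{BM} made this quantitative, proving for $d\ge2$ that
\[
\Omega(\delta^{1/d})\le f_d(\delta)\le O(\delta^{1/D}),\qquad D=O(2^d d^2\log d).
\]
They asked for the true exponent, even when $d=2$. They also asked whether polynomial bounds hold for all groups of polynomial growth, and raised the question of the rate when points may be added to the set.

We answer all three questions. In particular, $f_d(\delta)=\Theta(\delta^{1/d})$, with no loss in the exponent and no logarithmic factor. The main idea is to choose the size of a tile separately at each point, in proportion to the distance from the nearest violated equation, and to shape the tiles so that whatever remains of one after removing its neighbors can still be closed up into an action.

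Section \ref{ss:review} recalls the definitions and Section \ref{ss:results} states the results. Section \ref{ss:testing} gives consequences for property testing, and Section \ref{ss:previous} describes earlier work.

\subsection{A review of stability in permutations}\label{ss:review}

Let $S$ be a finite set and $\FF_S$ the free group on $S$. An \emph{equation-set} is a finite subset $E\subseteq\FF_S$. It \emph{defines} the group $\Gamma=\FF_S/\langle\!\langle E\rangle\!\rangle$. A tuple of permutations indexed by $S$ is the same as a finite $\FF_S$-set $X$. We view $X$ as a graph with an \emph{edge} $(x,s)$ from $x$ to $sx$ for each $x\in X$ and $s\in S$. An action $*$ of $\Gamma$ \emph{changes} the edge $(x,s)$ if $s*x\ne sx$.

\begin{defn}[\cite{BM}]
The \emph{local defect} and the \emph{global defect} of $X$ are
\begin{align*}
L_E(X)&=\frac1{|X|}\,\bigl|\{(x,w)\in X\times E: wx\ne x\}\bigr|,\\
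G_E(X)&=\frac1{|X|}\min_{*}\,\bigl|\{(x,s)\in X\times S: s*x\ne sx\}\bigr|,
\end{align*}
where $*$ ranges over the $\Gamma$-actions on the set $X$. The \emph{stability rate} is
\[
\SR_E(\delta)=\sup\{G_E(X):L_E(X)\le\delta\}.
\]
The \emph{degree} of $\Gamma$ is the infimum of the $D\ge1$ with $\SR_E(\delta)=O(\delta^{1/D})$. If it is finite, $\Gamma$ is \emph{polynomially stable}.
\end{defn}

In the flexible model of \cite[Section 6]{BM}, points may be added, and each new edge is paid for.

\begin{defn}
The \emph{flexible global defect} of $X$ is
\[
G^{\flex}_E(X)=\frac1{|X|}\min_{(Y,*)}\Bigl(|S|\,|Y\setminus X|+\bigl|\{(x,s)\in X\times S:s*x\ne sx\}\bigr|\Bigr),
\]
where $(Y,*)$ ranges over the finite $\Gamma$-sets with $Y\supseteq X$. The \emph{flexible rate} $\SR_E^{\flex}$ and the \emph{flexible degree} are defined as before, with $G_E^{\flex}$ in place of $G_E$.
\end{defn}

Throughout, implied constants and the letter $C$ may depend on $S$ and $E$, but never on $X$ or $\delta$. Rates are considered as $\delta\to0$.

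\subsection{Main results}\label{ss:results}

The \emph{rank} of a finitely generated abelian group means its torsion-free rank.

\begin{thm}\label{t:main}
Let $E$ define an abelian group of rank $d$. If $d\ge2$, then
\[
\SR_E(\delta)=\Theta(\delta^{1/d}).
\]
If $d\le1$, then $\SR_E(\delta)=O(\delta)$. Thus the degree is $\max\{d,1\}$.
\end{thm}

The upper bound is the new part. The lower bound is due to \cite{BM}, and we recover it from the examples used for the next theorem.

\begin{thm}\label{t:flex}
Let $E$ define an abelian group of rank $d\ge2$. Then
\[
\SR_E^{\flex}(\delta)=\Theta\bigl(\delta^{d/(3d-2)}\bigr).
\]
Thus the flexible degree is $3-2/d$.
\end{thm}

Here both bounds are new, apart from the lower bound for $d=2$: it is announced in \cite{BM} that the flexible degree of $\ZZ^d$ is at least $2$.

\begin{thm}\label{t:nil}
Every finitely generated group of polynomial growth is polynomially stable.
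\end{thm}

We do not determine the degree in Theorem \ref{t:nil}. The upper bounds in the three theorems are proved in Sections \ref{s:abelian}, \ref{s:flex} and \ref{s:nil}, and the lower bounds in Section \ref{s:lower}. Sections \ref{s:nil} and \ref{s:lower} can be read directly after Section \ref{s:graphs}.

\subsection{Application to property testing}\label{ss:testing}

The canonical tester of \cite{BM} draws $x\in X$ and $w\in E$ at random and rejects if $wx\ne x$. For an abelian group of rank $d\ge2$, Theorem \ref{t:main} says that $\Theta(\epsilon^{-d})$ repetitions are necessary and sufficient to reject, with constant probability, every input of global defect at least $\epsilon$.

Bradford \cite{Br} allows the tester to use any finite set $R$ of relations of $\Gamma$. His \emph{stability growth} $F_\Gamma(x)$ is the infimum of $\delta^{-1}\sum_{w\in R}|w|$ over the pairs $(\delta,R)$ with the following property: whenever each $w\in R$ moves less than a $\delta$-fraction of a finite $\FF_S$-set, some $\Gamma$-action changes less than a $1/x$-fraction of the edges of each generator. He deduced from \cite{BM} that $\Omega(x^{d/2})\le F_{\ZZ^d}(x)\le O(x^D)$.

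\begin{cor}\label{c:growth}
For $d\ge2$ and the standard generators, $F_{\ZZ^d}(x)=\Theta(x^d)$.
\end{cor}

\subsection{Previous work}\label{ss:previous}

Stability in permutations was introduced by Glebsky and Rivera \cite{GR}, who treated finite groups. Becker, Lubotzky and Thom \cite{BLT} proved that virtually polycyclic groups are stable, without a rate. To our knowledge, the bounds of \cite{BM} have not been improved since, and no rate was known for general nilpotent groups. Other quantitative results concern flexible stability of surface groups \cite{LLM}, uniform stability of amenable groups \cite{BC}, and Hilbert--Schmidt stability of the lamplighter group \cite{DV}.

Several of our ingredients have precedents. From \cite{BM} we take the local description of $X$ by a lattice, the use of a gap between its successive minima, the closing of a tile along coordinate directions, and the path-counting argument for lower bounds. Cutting overlapping boxes into rectangles is familiar from the marker regions of Gao and Jackson \cite{GJ}, and our choice of scales is that of a Whitney decomposition. Section \ref{s:flex} uses majority voting, and can be seen as a local counterpart of the theorem of Becker and Chapman \cite{BC}. Section \ref{s:nil} combines region growing \cite{Aw} with Weiss's idea of lifting pieces of a finite quotient \cite{We}. Its algebraic estimates are variants of results in \cite{MMNV,DP}, and we prove the versions that we need.

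\section{Stability and graphs of actions}\label{s:graphs}

Let $A$ be a finite subset, not necessarily invariant, of an $\FF_S$-set. Define $\cost(A)$ to be the least number of edges $(x,s)\in A\times S$ changed by a $\Gamma$-action on the set $A$. Thus $|X|\,G_E(X)=\cost(X)$. An edge $(x,s)$ \emph{leaves} $A$ if $x\in A$ and $sx\notin A$.

\begin{lem}\label{l:cost}
\begin{enumerate}
\item $\cost(A)\le|S||A|$, and $\cost$ is subadditive on disjoint unions.
\item At most $\cost(A)$ edges leave $A$.
\item If $f$ is an injection from $A$ into an $\FF_S$-set, and $f(sx)=sf(x)$ whenever $s\in S$ and $x,sx\in A$, then $\cost(f(A))\le\cost(A)$.
\end{enumerate}
\end{lem}
\begin{proof}
For (i), use the trivial action and disjoint unions of actions. An unchanged edge has both ends in $A$. This gives (ii), and it gives (iii) after transporting the action by $f$.
\end{proof}

The next lemma is from \cite[Section 2]{BM}. We include the proof to cover the flexible case.

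\begin{lem}\label{l:area}
\begin{enumerate}
\item A product of $a$ conjugates of elements of $E^{\pm1}$ moves at most $a\,L_E(X)|X|$ points of $X$.
\item If $E\subseteq\FF_S$ and $E'\subseteq\FF_{S'}$ define the same group, then $\SR_E(\delta)\le C\,\SR_{E'}(C\delta)+C\delta$. The same holds for flexible rates.
\end{enumerate}
\end{lem}
\begin{proof}
Each conjugate moves at most $L_E(X)|X|$ points, which gives (i). For (ii), choose homomorphisms $\alpha:\FF_{S'}\to\FF_S$ and $\beta:\FF_S\to\FF_{S'}$ inducing the identity on $\Gamma$. Let $L_E(X)\le\delta$. Through $\alpha$, the set $X$ is an $\FF_{S'}$-set, of local defect $O(\delta)$ by (i). Suppose that a $\Gamma$-action on $Y\supseteq X$ changes $k$ of its $S'$-edges. For $s\in S$, we have $s*x=\alpha(\beta(s))x$ for all but $O(k)$ points $x\in X$. By (i), $\alpha(\beta(s))x=sx$ for all but $O(\delta|X|)$ points.
\end{proof}

\section{The stability rate of abelian groups}\label{s:abelian}

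In this section and the next,
\[
\Gamma=\ZZ^d\times\Gamma_0,\qquad \Gamma_0=\prod_{i=d+1}^m\ZZ/\beta_i\ZZ,\qquad\beta_i\ge2,
\]
with standard generators $e_1,\dots,e_m$. By Lemma \ref{l:area}(ii) we may take $S=\{s_1,\dots,s_m\}$, and let $E$ consist of the commutators $[s_i,s_j]$ and the powers $s_i^{\beta_i}$, $i>d$. For $v\in\Gamma$ put
\[
|v|=\max_{i\le d}|v_i|,\qquad \hat v=s_1^{v_1}\cdots s_m^{v_m}\quad(0\le v_i<\beta_i\text{ for }i>d),
\]
and let $Q_r=\{v\in\Gamma:|v|\le r\}$.

Let $X$ be an $\FF_S$-set with $n$ points. A map $f$ from a subset of $\Gamma$ to $X$ is \emph{equivariant} if $f(v+e_i)=s_if(v)$ whenever $v$ and $v+e_i$ are in its domain. For $x\in X$ write $f_x(v)=\hat vx$.

\begin{defn}
The \emph{regularity radius} $\rho(x)$ is the supremum of the integers $r\ge1$ such that $f_x$ is equivariant on $Q_r$. If there is no such $r$, then $\rho(x)=0$.
\end{defn}

Both of our upper bounds for abelian groups rest on the following estimate.

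\begin{prop}\label{p:pointwise}
$\displaystyle\cost(X)\le C\sum_{x\in X}\frac1{1+\rho(x)}$.
\end{prop}

\subsection{Proof plan}

If $L_E(X)\le\delta$, then only $O(r^d\delta n)$ points have $\rho<r$. For $d\ge2$, the sum in Proposition \ref{p:pointwise} is therefore $O(\delta^{1/d}n)$.

To prove the proposition we reduce to $\Gamma=\ZZ^m$. Near $x$, the graph $X$ then looks like $\ZZ^m/H$ for a subgroup $H$ (Section \ref{ss:charts}). We cover $X$ by tiles whose radius is comparable to $\rho$, and remove from each tile the larger ones that meet it. Each remaining piece should cost no more than a constant times the boundary of its tile.

The difficulty is the shape of the pieces. Filling a region with slanted faces by smaller and smaller boxes loses a logarithm, and tiles adapted to $H$ naturally have slanted faces. In Section \ref{ss:stairs} we replace these faces by staircases, with one level of steps for each successive minimum of $H$. In Section \ref{ss:closing} we show, by induction on the number of levels, that regions bounded by a few staircases have the desired cost. Section \ref{ss:tiling} assembles the tiles.

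\subsection{The local structure of $X$}\label{ss:charts}

Call a product of $d$ integer intervals with $\Gamma_0$ a \emph{rectangle}. Rectangles are connected, and so are their intersections. Hence \emph{two equivariant maps on rectangles that agree at one point agree wherever both are defined}. Also, an equivariant map on $Q_r$ that sends $0$ to $x$ is the restriction of $f_x$.

\begin{lem}\label{l:charts}
Let $1\le\rho(x)<\infty$.
\begin{enumerate}
\item If $|u|\le\rho(x)$ and $y=f_x(u)$, then $\rho(y)\ge\rho(x)-|u|$, and $f_y(v)=f_x(u+v)$ for $|v|\le\rho(x)-|u|$. If $|u|\le\rho(x)/2$, then also $x=f_y(-u)$ and $\rho(y)\le\rho(x)+|u|$.
\item If $|u|,|v|\le\rho(x)/2$, then $f_x(u)=f_x(v)$ if and only if $f_x(u-v)=x$.
\item Suppose that $\Gamma=\ZZ^m$, and let $t=\rho(x)/(4m)$. Let $H(x)$ be the subgroup generated by $\Sigma=\{v\in Q_t:f_x(v)=x\}$. Then $H(x)\cap Q_t=\Sigma$.
\end{enumerate}
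\end{lem}
\begin{proof}
For (i), translate the equivariant map $f_x$, and for the last assertion exchange $x$ and $y$. For (ii), the equivariant maps $f_x(u+\cdot)$ and $f_x(v+\cdot)$ on $Q_{\rho(x)/2}$ agree at $0$ if and only if they agree at $-v$.

For (iii) we use the Steinitz lemma \cite{GS}: vectors of norm at most $t$ in an $m$-dimensional normed space whose sum is zero can be ordered so that all partial sums have norm at most $mt$. By (ii), $\Sigma=-\Sigma$, so any $v\in H(x)\cap Q_t$ is a sum of elements of $\Sigma$. Order these summands together with $-v$ as in the Steinitz lemma, and rotate the order so that $-v$ is last. All partial sums now have norm at most $2mt=\rho(x)/2$. By (ii), adding an element of $\Sigma$ to a partial sum does not change its image under $f_x$. Hence $f_x(v)=x$.
\end{proof}

Write $\bad(r)=|\{x\in X:\rho(x)<r\}|$.

\begin{lem}\label{l:count}
We have $\bad(1)\le C\,L_E(X)\,n$. For integers $1\le\ell\le r$,
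\[
\bad(r)\le(3r/\ell)^d\bad(\ell).
\]
\end{lem}
\begin{proof}
The condition $\rho(x)\ge1$ says that a fixed finite set of relations of $\Gamma$ holds at $x$. So the first claim follows from Lemma \ref{l:area}(i).

Next we show that if $1\le k=\rho(x)<\infty$, then $\rho(f_x(v))=0$ for some $v\in Q_k$. Otherwise, for each $p\in Q_k$ there is an equivariant map $g_p$ on $p+Q_1$ with $g_p(p)=f_x(p)$, and it agrees with $f_x$ on $(p+Q_1)\cap Q_k$. For $u\in Q_{k+1}$, let $p(u)\in Q_k$ be obtained by truncating the first $d$ coordinates, and put $f(u)=g_{p(u)}(u)$. Consider $u,u+e_i\in Q_{k+1}$, with truncations $p,p'$. Both $p'$ and $u+e_i$ lie in $p+Q_1$. The maps $g_p$ and $g_{p'}$ agree at $p'$, and hence at $u+e_i$. So $f(u+e_i)=g_p(u+e_i)=s_if(u)$. Thus $\rho(x)\ge k+1$, a contradiction.

Now let $\ell\le\rho(x)<r$, and take $v$ as above. Rounding toward zero gives $v'\in(\ell\ZZ^d\times\{0\})\cap Q_{\rho(x)}$ with $|v-v'|\le\ell-1$. Put $y=f_x(v')$. If $\rho(y)\ge\ell$, then $f_x(v)=f_y(v-v')$ has positive regularity radius, which is false. So whenever $\rho(x)<r$, there is $v'\in(\ell\ZZ^d\times\{0\})\cap Q_r$ with $\rho(\widehat{v'}x)<\ell$. (Take $v'=0$ if $\rho(x)<\ell$.) There are at most $(3r/\ell)^d$ such vectors, and each $\widehat{v'}$ is a permutation of $X$.
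\end{proof}

\subsection{Staircase coordinates}\label{ss:stairs}

In Sections \ref{ss:stairs}--\ref{ss:tiling} we assume that $\Gamma=\ZZ^m$, and $|\cdot|$ is the supremum norm on $\RR^m$. Implied constants do not depend on the subgroup $H$ below. We fix once an enumeration of $\ZZ^m$ in order of nondecreasing norm.

Let $H\le\ZZ^m$ have rank $k$. Put $V_0=H_0=\{0\}$, $\lambda_0=1$ and $\lambda_{k+1}=\infty$. For $1\le j\le k$, let $u_j$ be the first vector of $H\setminus V_{j-1}$, and set
\[
\lambda_j=|u_j|,\qquad V_j=V_{j-1}+\RR u_j,\qquad H_j=H\cap V_j.
\]
The integers $\lambda_1\le\dots\le\lambda_k$ are the successive minima of $H$. Let $b_j$ be the first vector with $H_j=H_{j-1}+\ZZ b_j$. Then
\begin{equation}\label{e:basis}
|b_j|\le m\lambda_j,\qquad\operatorname{dist}(b_j,V_{j-1})\ge\lambda_j/C.
\end{equation}
For the first inequality, expand a generator of $H_j$ modulo $H_{j-1}$ in $u_1,\dots,u_j$. The last coefficient has absolute value at most $1$, and the others can be reduced modulo $1$. For the second, write $b_j=z+\sum_{i<j}c_iu_i$ with $|z|$ minimal. By Dirichlet's theorem there is an integer $1\le q\le(2m)^m$ such that every $qc_i$ is within $1/(2m)$ of an integer. Then $H\setminus V_{j-1}$ contains a vector of norm at most $q|z|+\lambda_j/2$, so $q|z|\ge\lambda_j/2$.

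We next perform Gaussian elimination. Let $I_0=\{1,\dots,m\}$ and $\pi_0=\mathrm{id}$. Given $I_{j-1}$ and $\pi_{j-1}$, put $w_j=\pi_{j-1}(b_j)$ and $h_j=|w_j|$. Let $p_j\in I_{j-1}$ be the first coordinate at which this norm is attained. Replacing $b_j$ by $-b_j$ if necessary, we assume that $(w_j)_{p_j}=h_j$. Set
\[
I_j=I_{j-1}\setminus\{p_j\},\qquad \pi_j(v)=\pi_{j-1}(v)-\frac{\pi_{j-1}(v)_{p_j}}{h_j}\,w_j.
\]
Inductively, $\pi_j$ is the projection onto $\RR^{I_j}$ along $V_j$, and its norm is at most $2^j$. Since $b_j-w_j\in V_{j-1}$, \eqref{e:basis} gives $h_j=\Theta(\lambda_j)$.

The \emph{staircase coordinates} $\phi_j:\ZZ^m\to\ZZ^{I_j}$ are integer versions of the $\pi_j$. Let $\phi_0=\mathrm{id}$, and define
\begin{align*}
\nu_j(v)&=\max\{a\in\ZZ:\phi_{j-1}(v-ab_j)_{p_j}\ge0\},\\
\phi_j(v)&=\phi_{j-1}\bigl(v-\nu_j(v)b_j\bigr)\big|_{I_j}.
\end{align*}
Write $U_j=\ZZ^m/H_j$. We identify subsets of $U_j$ with $H_j$-invariant subsets of $\ZZ^m$.

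\begin{lem}\label{l:stairs}
These maps are well defined, and they have the following properties.
\begin{enumerate}
\item $\phi_j(v)=\pi_j(v)+O(\lambda_j)$, and $\nu_j(v)=\pi_{j-1}(v)_{p_j}/h_j+O(1)$.
\item $\phi_j(v+h+z)=\phi_j(v)+z$ for $h\in H_j$ and $z\in\ZZ^{I_j}$. The function $\nu_j$ is $H_{j-1}$-invariant, and $\nu_j(v+b_j)=\nu_j(v)+1$.
\item Every fiber of $\phi_j:U_j\to\ZZ^{I_j}$ has $\mu_j=h_1\cdots h_j$ points, where $\mu_0=1$.
\item There are $C_1,C_2\ge1$, depending only on $m$, such that for $r\ge\lambda_j$,
\[
Q_r\subseteq\{|\phi_j|\le C_1r\}\subseteq Q_{C_2r}+H_j.
\]
\item If $H'\cap Q_t=H\cap Q_t$ and $m\lambda_j\le t$, then $H$ and $H'$ give the same objects with indices at most $j$.
\end{enumerate}
\end{lem}
\begin{proof}
We prove (i) and (ii) by induction. We have
\[
\phi_{j-1}(v-ab_j)=\pi_{j-1}(v)-aw_j+O(\lambda_{j-1}).
\]
Since $h_j=\Theta(\lambda_j)$, the $p_j$-th coordinate shows that the maximum exists and is as in (i). Substituting it gives the estimate for $\phi_j$. By induction, $\nu_j$ is invariant under $H_{j-1}+\ZZ^{I_j}$, and adding $b_j$ increases it by $1$. This gives (ii).

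By (ii), a fiber has $[\ZZ^m:H_j+\ZZ^{I_j}]$ points. This index is the absolute determinant of $b_1,\dots,b_j$ and $(e_i)_{i\in I_j}$. Replacing $b_j$ by $w_j$, and then by $h_je_{p_j}$, does not change the determinant. This gives (iii) by induction.

Part (iv) follows from (i), because $v-\pi_j(v)\in V_j$ and every point of $V_j$ is within $m\lambda_j$ of $H_j$. In (v), the vectors $u_i$ with $i\le j$ are the same for both groups. By \eqref{e:basis}, so are the subgroups $H_i$, since they are generated by their elements in $Q_t$. These data determine all the rest.
\end{proof}

\begin{defn}
A \emph{$j$-half-space} is a translate, by any element of $\ZZ^m$, of a set $\{v:\phi_j(v)_i\ge0\}$ with $i\in I_j$. A \emph{$j$-box} is the preimage in $U_j$, under $\phi_j$, of a product of finite integer intervals. A subset of $U_j$ has \emph{$j$-complexity at most $M$} if it is a Boolean combination of at most $M$ $j$-half-spaces.
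\end{defn}

By Lemma \ref{l:stairs}(ii), a $j$-box has $j$-complexity at most $2m$. The next lemma says that, on a small enough set, a staircase has few steps.

\begin{lem}\label{l:descent}
Let $l<j$, and let $Z\subseteq\ZZ^m$ have diameter at most $M\lambda_{l+1}$. Then every $j$-half-space coincides on $Z$ with a set of $l$-complexity $O_M(1)$. If $l=j-1$, so does the set $\{\nu_j=0\}$.
\end{lem}
\begin{proof}
Suppose first that $l=j-1$. By Lemma \ref{l:stairs}(i), the values of $\nu_j$ on $Z$ lie in an interval $J$ of length $O_M(1)$. Let $W=\{v:\phi_{j-1}(v)_{p_j}\ge0\}$. For $a\in J$, the set $\{\nu_j=a\}$ coincides on $Z$ with
\[
(ab_j+W)\setminus\bigcup_{a'\in J,\ a'>a}(a'b_j+W).
\]
On $\{\nu_j=a\}$, the half-space $\{(\phi_j)_i\ge0\}$ coincides with $ab_j+\{(\phi_{j-1})_i\ge0\}$. This proves the claim for these half-spaces, and for their translates by translating $Z$. For general $l$, apply this step for $j,j-1,\dots,l+1$ in turn. All the corresponding minima are at least $\lambda_{l+1}$.
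\end{proof}

\subsection{Closing up sets of bounded complexity}\label{ss:closing}

\begin{prop}\label{p:closing}
Let $0\le j\le k$ and $r\ge\lambda_j$. Suppose that $A\subseteq U_j$ has $j$-complexity at most $M$, and that $|\phi_j|\le Mr$ on $A$. Then
\[
\cost(A)=O_M\bigl(\mu_jr^{m-j-1}\bigr).
\]
\end{prop}
\begin{proof}
We use induction on $j$, for all $M$ simultaneously. If $j=m$, then $A$ is empty or is the finite $\ZZ^m$-set $U_m$, and its cost is zero. So assume that $j<m$. Divide $U_j$ into \emph{cells}, namely the $j$-boxes
\[
D_z=\phi_j^{-1}\bigl(\lambda_jz+[0,\lambda_j)^{I_j}\bigr),\qquad z\in\ZZ^{I_j}.
\]

\emph{Step 1: a single cell.} We claim that for every set $A'$ of $j$-complexity at most $M$ and every cell,
\begin{equation}\label{e:cell}
\cost(A'\cap D_z)=O_M\bigl(\mu_j\lambda_j^{m-j-1}\bigr).
\end{equation}
For $j=0$, cells are single points and this is clear. Let $j\ge1$. After a translation, $z=0$. The projection $U_{j-1}\to U_j$ maps $\{\nu_j=0\}$ bijectively onto $U_j$. Let $\tilde A\subseteq\{\nu_j=0\}$ be the lift of $A'\cap D_0$.

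On $\{\nu_j=0\}$, the $I_j$-coordinates of $\phi_{j-1}$ are those of $\phi_j$, and the remaining coordinate is $O(\lambda_j)$ by Lemma \ref{l:stairs}(i). So $\tilde A$ lies in a $(j-1)$-box $Z=\{|\phi_{j-1}|\le C\lambda_j\}$. By Lemma \ref{l:stairs}(iv), $Z$ is the image of a subset of $\ZZ^m$ of diameter $O(\lambda_j)$. Lemma \ref{l:descent} now shows that
\[
\tilde A=Z\cap\{\nu_j=0\}\cap A'\cap D_0
\]
has $(j-1)$-complexity $O_M(1)$. The induction hypothesis, with $r=\lambda_j$, gives $\cost(\tilde A)=O_M(\mu_{j-1}\lambda_j^{m-j})$. Since $\mu_j=\Theta(\mu_{j-1}\lambda_j)$, Lemma \ref{l:cost}(iii) gives \eqref{e:cell}.

\emph{Step 2: a box.} Put $R=\lceil Mr/\lambda_j\rceil$. Let $P$ be a $j$-box that is a union of cells $D_z$ with $|z|\le R$, and let $(\sigma_i)_{i\in I_j}$ be its side lengths. By Lemma \ref{l:stairs}(ii), $P$ is a fundamental domain for the action of $\bigoplus_{i\in I_j}\sigma_i\ZZ e_i$ on $U_j$. Identifying $P$ with the quotient gives a $\ZZ^m$-action on $P$ that changes only the edges leaving $P$.

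Along an edge, $\phi_j$ changes by $O(\lambda_j)$. So an edge leaving $P$ starts in one of the $O(R^{m-j-1})$ cells that lie within $O(1)$ layers of a face of $P$, and it leaves that cell. By Lemma \ref{l:cost}(ii) and \eqref{e:cell} with $A'=U_j$, only $O(\mu_j\lambda_j^{m-j-1})$ edges leave each cell. Hence $\cost(P)=O_M(\mu_jr^{m-j-1})$.

\emph{Step 3: the set $A$.} The cells with $|z|\le R$ cover $A$. By Lemma \ref{l:stairs}(i), each half-space used to define $A$ agrees with a set $\{(\phi_j)_i\ge c\}$ outside the slab $|(\phi_j)_i-c|\le C\lambda_j$. For each such half-space, mark the $O(1)$ values of $z_i$ whose layers of cells meet this slab.

Among the cells with $|z|\le R$, there are $O_M(R^{m-j-1})$ with a marked coordinate. We bound the cost of their intersections with $A$ by \eqref{e:cell}. In each direction, the unmarked values form $O_M(1)$ intervals. So the other cells form $O_M(1)$ boxes, each contained in $A$ or disjoint from it. We bound their costs by Step 2, and add.
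\end{proof}

\subsection{The tiling algorithm}\label{ss:tiling}

\begin{proof}[Proof of Proposition \ref{p:pointwise} for $\Gamma=\ZZ^m$]
An orbit containing a point with $\rho=\infty$ is already a $\ZZ^m$-set, so we discard such orbits. Fix a constant $K$ that is large compared with $m$ and $C_2$. Call $x$ \emph{deep} if $\rho(x)\ge K^{m+2}$.

\emph{Step 1: the tile of a deep point.} Apply Section \ref{ss:stairs} to the group $H(x)$ of Lemma \ref{l:charts}(iii). It has at most $m$ successive minima. So we can choose
\[
r=r(x)\in\{\rho(x)/K^q:2\le q\le m+2\}
\]
such that none of them lies in $(r,Kr]$. Let $j=j(x)$ be the index with $\lambda_j\le r$ and $\lambda_{j+1}>Kr$. By Lemma \ref{l:charts}(ii) and (iii),
\[
f_x(u)=f_x(v)\iff u-v\in H_j\qquad(u,v\in Q_{Kr/2}).
\]
Thus $f_x$ identifies the box $\tilde T_x=\{|\phi_j|\le C_1r\}\subseteq U_j$ with a subset $T_x\subseteq X$, preserving the edges within the box. We call $T_x$ the \emph{tile} of $x$. By Lemma \ref{l:stairs}(iv),
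\[
f_x(Q_r)\subseteq T_x\subseteq f_x(Q_{C_2r}),
\]
and
\begin{equation}\label{e:member}
f_x(v)\in T_x\iff|\phi_j(v)|\le C_1r\qquad(v\in Q_{Kr/2}).
\end{equation}
Let $O_x=f_x(Q_{r/2})$. The set $Q_{C_2r}$ is covered by $O(1)$ translates of $Q_{r/2}$, whose images in $U_j$ all have size $|O_x|$. Therefore
\begin{equation}\label{e:core}
\mu_jr^{m-j}\le|T_x|\le C|O_x|.
\end{equation}

\emph{Step 2: selection.} Go through the deep points in order of nonincreasing $r(x)$. Select a point if it lies in no tile of a previously selected point. For a selected $x$, let $P_x$ be $T_x$ with the tiles of all previously selected points removed. The sets $P_x$ are disjoint and cover all deep points.

The sets $O_x$ of the selected points are also disjoint. Indeed, suppose that $y$ is selected before $x$ and that $O_x$ meets $O_y$. Then Lemma \ref{l:charts}(i) gives $x\in f_y(Q_{r(y)})\subseteq T_y$, which is impossible.

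\emph{Step 3: the pieces have bounded complexity.} Fix a selected $x$. Let $y$ be selected before $x$, with $T_y\cap T_x\ne\emptyset$. Then $f_x(u)=f_y(u')$ for some $u,u'$ with
\[
|u|\le C_2r(x)\le\rho(x)/K,\qquad |u'|\le C_2r(y)\le\rho(y)/K.
\]
Lemma \ref{l:charts}(i) gives $\rho(x)/2\le\rho(y)\le2\rho(x)$. It also gives $y=f_x(w)$ for $w=u-u'$, where
\[
|w|\le2C_2r(y)\le4\rho(x)/K.
\]

There are only $O(1)$ such points $y$. To see this, let $y$ and $y'=f_x(w')$ be two of them, with $y$ selected first. Then $y'=f_y(w'-w)\notin T_y$. Hence $|w'-w|>r(y)\ge r(x)\ge\rho(x)/K^{m+2}$. So the vectors $w$ are separated by a fixed multiple of $\rho(x)$, and they all lie in $Q_{\rho(x)}$.

Put $t=\rho(x)/(8m)$. For $v\in Q_t$, Lemma \ref{l:charts} gives
\[
f_y(v)=y\iff f_x(w+v)=f_x(w)\iff f_x(v)=x,
\]
and hence $H(x)\cap Q_t=H(y)\cap Q_t$. Also $mr(x)\le mr(y)\le t$. By Lemma \ref{l:stairs}(v), we have $j(y)\ge j(x)$, and the two groups have the same staircase coordinates up to index $j(y)$.

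Let $v\in Q_{C_2r(x)}$. Then $f_x(v)=f_y(v-w)$ and $|v-w|\le3C_2r(y)\le Kr(y)/2$. By \eqref{e:member} for $y$,
\[
f_x(v)\in T_y\iff|\phi_{j(y)}(v-w)|\le C_1r(y).
\]
The right side defines a set of $j(y)$-complexity at most $2m$. The cube $Q_{C_2r(x)}$ has diameter at most $\lambda_{j(x)+1}$. So on this cube the same set coincides with one of $j(x)$-complexity $O(1)$, by Lemma \ref{l:descent} if $j(y)>j(x)$. It follows that the subset of $\tilde T_x$ corresponding to $P_x$ has $j(x)$-complexity $O(1)$.

\emph{Step 4: summation.} By Proposition \ref{p:closing}, Lemma \ref{l:cost}(iii) and \eqref{e:core},
\[
\cost(P_x)\le\frac{C|O_x|}{r(x)}\le C'\sum_{z\in O_x}\frac1{1+\rho(z)}.
\]
The last inequality holds because $\rho(z)\le2\rho(x)\le2K^{m+2}r(x)$ on $O_x$. The sets $O_x$ are disjoint. A point $z$ outside all the $P_x$ is not deep, so it costs at most $m\le C/(1+\rho(z))$. Subadditivity completes the proof.
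\end{proof}

\subsection{Proof of the upper bound}

We return to $\Gamma=\ZZ^d\times\Gamma_0$.

\begin{proof}[Proof of Proposition \ref{p:pointwise} in general]
Composing with $\ZZ^m\to\Gamma$ shows that the regularity radius for $\ZZ^m$ is at least the one for $\Gamma$. So some $\ZZ^m$-action $*$ on $X$ changes only $k\le C\sum_x(1+\rho(x))^{-1}$ edges. Let $W$ be the set of points moved under $*$ by some $s_i^{\beta_i}$. This set is $*$-invariant. If $x\in W$, then either $\rho(x)=0$ or the path of some $s_i^{\beta_i}$ from $x$ contains a changed edge. Hence $|W|\le\bad(1)+Ck$. Making the action trivial on $W$ gives the required $\Gamma$-action.
\end{proof}

\begin{cor}\label{c:scale}
If $d\ge2$, then for every integer $\ell\ge1$,
\[
\cost(X)\le C\Bigl(\bad(\ell)+\ell^{-1}\bad(\ell)^{1/d}\,n^{1-1/d}\Bigr).
\]
\end{cor}
\begin{proof}
Group the points with $2^a\ell\le\rho<2^{a+1}\ell$. By Lemma \ref{l:count},
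\[
\sum_x\frac1{1+\rho(x)}\le\bad(\ell)+\frac C\ell\sum_{a\ge0}2^{-a}\min\{n,\,2^{ad}\bad(\ell)\}.
\]
Since $d\ge2$, the terms increase geometrically until $2^{ad}\bad(\ell)$ reaches $n$, and then decrease geometrically. Their sum is $O(\bad(\ell)^{1/d}n^{1-1/d})$.
\end{proof}

\begin{proof}[Proof of the upper bounds in Theorem \ref{t:main}]
Let $L_E(X)\le\delta\le1$, so that $\bad(1)\le C\delta n$. For $d\ge2$, apply Corollary \ref{c:scale} with $\ell=1$.

For $d\le1$, let $X_0=\{x:\rho(x)\ge1\}$. The torsion generators define a $\Gamma_0$-action on $X_0$. If $d=0$, extend it trivially. If $d=1$, they define a $\Gamma_0$-action on $X_0\cup s_1X_0$, and $s_1:X_0\to s_1X_0$ is an isomorphism of $\Gamma_0$-sets. Extend this action trivially to $X$. Counting orbits of each type shows that $X\setminus X_0$ and $X\setminus s_1X_0$ are isomorphic $\Gamma_0$-sets. Redefine $s_1$ on $X\setminus X_0$ to be such an isomorphism. In both cases, only edges starting outside $X_0$ are changed, and there are $O(\delta n)$ of them.
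\end{proof}

\section{The flexible rate of abelian groups}\label{s:flex}

Adding points allows us to repair all defects below a given scale $\ell$, and Corollary \ref{c:scale} then handles the rest. The new points are those that nearby points of $X$, by majority, expect to exist.

\begin{prop}\label{p:heal}
Let $L_E(X)\le\delta$, let $\ell\ge1$ be an integer, and put $\eta=\delta\ell^2$. There are a finite $\FF_S$-set $Y$ and an injection $\iota:X\to Y$ such that:
\begin{enumerate}
\item $|Y|-|X|=O(\eta n)$;
\item $\iota(sx)=s\iota(x)$ for all but $O(\eta n)$ edges $(x,s)$;
\item all but $O(\eta n)$ points of $Y$ have regularity radius at least $\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
For $v,w\in Q_{6\ell}$, the word $\hat w\hat v$ can be turned into $\widehat{w+v}$ by applying $O(\ell^2)$ relators. By Lemma \ref{l:area}(i), these two words disagree at $O(\eta n)$ points.

Put $\theta=|Q_\ell|/10$. Call $(v,x)\in Q_{4\ell}\times X$ \emph{reliable} if $\hat w\hat vx=\widehat{w+v}\,x$ for all but at most $\theta$ elements $w\in Q_{6\ell}$. Call $x$ \emph{sound} if $(v,x)$ is reliable for all but at most $\theta$ elements $v\in Q_{4\ell}$. By Markov's inequality, for each $v$ there are $O(\eta n)$ unreliable pairs $(v,x)$. By Markov's inequality again, there are $O(\eta n)$ unsound points.

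For $u\in Q_\ell$ and $x\in X$, define
\[
g_{u,x}:Q_{3\ell}\to X,\qquad g_{u,x}(w)=\widehat{w+u}\,x.
\]
Let $\Omega$ be the set of pairs $(u,x)$ with $u\in Q_\ell$ and $x$ sound. Write $(u,x)\sim(u',x')$ if $g_{u,x}$ and $g_{u',x'}$ agree at more than $2\theta$ points.

\emph{If $(u,x)\sim(u',x')$ in $\Omega$, then the two maps disagree at no more than $2\theta$ points.} Indeed, there is a point of agreement $w_0$ such that both $(w_0+u,x)$ and $(w_0+u',x')$ are reliable. Let $z$ be the common value at $w_0$. Each of the two maps agrees with $w\mapsto\widehat{w-w_0}\,z$ outside a set of size at most $\theta$.

It follows that $\sim$ is an equivalence relation on $\Omega$. Moreover, if $(u,x)\sim(u',x')$ and $u+v,u'+v\in Q_\ell$, then $(u+v,x)\sim(u'+v,x')$. This is because $Q_\ell+v\subseteq Q_{3\ell}$, so the translated maps agree at $|Q_\ell|-2\theta>2\theta$ points at least.

Let $Y_0=\Omega/{\sim}$, and write $[u,x]$ for a class. By the last paragraph, the rule
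\[
s_i[u,x]=[u+e_i,x]\qquad(u,\ u+e_i\in Q_\ell)
\]
defines a partial injection of $Y_0$. Extend each of these arbitrarily to a permutation. For sound $x$, put $\iota(x)=[0,x]$. This map is injective, because each $\hat w$ is a permutation of $X$. The map $u\mapsto[u,x]$ is equivariant on $Q_\ell$, so $\rho(\iota(x))\ge\ell$. If $x$ and $s_ix$ are sound and $(e_i,x)$ is reliable, then $s_i\iota(x)=[e_i,x]=\iota(s_ix)$.

We now count the classes outside the image of $\iota$. Let $\xi=[u,x]$ be one. For at least $|Q_\ell|-\theta$ elements $v\in Q_\ell$, the pair $(u-v,x)$ is reliable. For each such $v$, put $z=\widehat{u-v}\,x$. Then $g_{v,z}$ and $g_{u,x}$ disagree at no more than $\theta$ points. In particular, $(v,z)$ determines $\xi$.

If $(v,z)$ were reliable and $y=\hat vz$ were sound, then $g_{0,y}$ and $g_{v,z}$ would disagree at no more than $\theta$ points. This would give $\xi=\iota(y)$. Hence $(v,z)$ is unreliable or $\hat vz$ is unsound. Only $O(\eta n|Q_\ell|)$ pairs in $Q_\ell\times X$ have this property, so there are $O(\eta n)$ classes $\xi$.

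Finally, obtain $Y$ from $Y_0$ by adding a fixed point $\iota(x)$ for each unsound $x$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{t:flex}]
Let $L_E(X)\le\delta\le1$, and take $\ell=\lceil\delta^{-(d-1)/(3d-2)}\rceil$. Then $\delta\ell^2=O(1)$, so the set $Y$ of Proposition \ref{p:heal} has $O(n)$ points. Identify $X$ with $\iota(X)$, and apply Corollary \ref{c:scale} to $Y$. This gives
\[
G_E^{\flex}(X)\le C\bigl(\delta\ell^2+\ell^{-1}(\delta\ell^2)^{1/d}\bigr)=O\bigl(\delta^{d/(3d-2)}\bigr).\qedhere
\]
\end{proof}

\section{Groups of polynomial growth are polynomially stable}\label{s:nil}

Let $E\subseteq\FF_S$ define a group $\Gamma$ of polynomial growth. By Gromov's theorem \cite{Gr}, $\Gamma$ has a torsion-free nilpotent normal subgroup $N$ of finite index. Its Dehn function is therefore polynomially bounded \cite{GHR}. Let $B(t)\subseteq\Gamma$ be the ball of radius $t$ in the word metric. In this section, $\hat g$ is a fixed shortest word for $g\in\Gamma$, and distances and connectivity in graphs ignore the directions of edges.

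We will cut $X$ into pieces that embed in coset spaces $\Gamma/H$, where $H$ has short generators and few conjugates. Each piece is then cut further and reassembled into copies of a finite quotient of $\Gamma/H$.

\subsection{Subgroups with short generators}

For $H\le\Gamma$, let $\chi(H)$ be the sum of its Hirsch length and $|HN/N|$. This function is monotone, with values in $\{1,\dots,\chi(\Gamma)\}$.

\begin{lem}\label{l:algebra}
There is an integer $\kappa$ such that the following hold for every integer $t\ge2$, every $A\subseteq B(t)$, and $H=\langle A\rangle$.
\begin{enumerate}
\item Every element of $H\cap B(t)$ is a product of at most $t^\kappa$ elements of $A^{\pm1}$.
\item As $A$ varies, at most $t^\kappa$ subgroups $H$ occur.
\item If $H\le H'\le\Gamma$ and $\chi(H)=\chi(H')$, then $H'$ is generated by a subset of $B(t^\kappa)$.
\item There is a normal subgroup $\Delta$ of $\Gamma$, of index at most $t^\kappa$, with $H\Delta\cap B(t)\subseteq H$.
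\end{enumerate}
\end{lem}
\begin{proof}
We use the following standard facts about Mal'cev coordinates \cite{Ha,MMNV}. There are $a_1,\dots,a_h\in N$ such that the groups $N_i=\langle a_i,\dots,a_h\rangle$ form a central series of $N$ with infinite cyclic factors. Every element of the real completion $N_\RR$ is uniquely $a_1^{\gamma_1}\cdots a_h^{\gamma_h}$, and $N$ is the set of elements with integer coordinates $\gamma_i$. Products and real powers are given by polynomials with rational coefficients. On $N$, the word length and $\max_i|\gamma_i|$ are polynomially bounded in terms of each other.

In this proof, \emph{small} means at most $t^C$ in absolute value, with $C$ depending only on $\Gamma$ and $S$. Put $H^0=H\cap N$. Each coset of $H^0$ in $H$ has a representative that is a word of bounded length in $A$. By Schreier's lemma, $H^0$ is also generated by words of bounded length in $A$.

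\emph{An echelon basis.} Suppose that $H\cap N_i$ is generated by a set $A_i$ of words of small length in $A$. The integers $\gamma_i(b)$, $b\in A_i$, are bounded by a small $M$. If all of them vanish, put $A_{i+1}=A_i$, $g_i=a_i$ and $q_i=1$.

Otherwise, call $i$ a \emph{pivot}, and let $q_i$ be their greatest common divisor. It is a signed sum of at most $2M$ of them. Indeed, modulo a nonzero one, $a$, it is a sum of fewer than $|a|$ of them, and at most $M$ copies of $\pm a$ correct the difference. So there is $g_i\in H\cap N_i$, a word of small length in $A$, with $\gamma_i(g_i)=q_i$. For $b\in A_i$, put
\[
c_0=bg_i^{-\gamma_i(b)/q_i},\qquad c_{l+1}=c_l^{-1}g_i^{-1}c_lg_i.
\]
These elements lie in $N_{i+1}$, and $c_h=1$. Let $A_{i+1}$ consist of all of them, as $b$ varies. They are words of small length in $A$. The group $\langle A_{i+1}\rangle$ is normalized by $g_i$, and together with $g_i$ it generates $H\cap N_i$. It is therefore $H\cap N_{i+1}$.

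Having constructed $g_1,\dots,g_h$, we can write every $g\in N_\RR$ uniquely as
\[
g=g_1^{\tau_1(g)}\cdots g_h^{\tau_h(g)}.
\]
To do so, take $\tau_1=\gamma_1(g)/q_1$, replace $g$ by $g_1^{-\tau_1}g$, and continue. We have $g\in H^0$ if and only if $\tau_i(g)$ is an integer for pivots $i$ and zero for the other $i$. The procedure shows that $\tau_i$ is a fixed rational polynomial in the coordinates of $g,g_1,\dots,g_h$ and in $1/q_1,\dots,1/q_h$. As a polynomial in the coordinates of $g$, it thus has bounded degree, small coefficients and a small common denominator.

\emph{Proof of (i) and (ii).} Multiply an element of $H\cap B(t)$ by a coset representative to bring it into $H^0$. Its exponents $\tau_i$ are then small, which gives (i). The group $H$ is generated by the pivot elements $g_i$ and the coset representatives. These are boundedly many elements of small length, so polynomial growth gives (ii).

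\emph{Proof of (iii).} We have $H'=H(H'\cap N)$, and $H^0$ has finite index in $H'\cap N$. Let $g\in H'\cap N$, and let $i$ be a non-pivot. The polynomial $\sigma\mapsto\tau_i(g^\sigma)$ vanishes at infinitely many integers, so $\tau_i(g)=0$. For a pivot $i$, right multiplication by $g_i$ adds $1$ to $\tau_i$ and preserves $\tau_1,\dots,\tau_{i-1}$. Hence $gH^0$ contains an element with all $\tau_i\in[0,1)$. This element has small coordinates, and so it has small length.

\emph{Proof of (iv).} Let $c$ be a common denominator of the product and power polynomials. For a positive multiple $q$ of $c$, let $\Delta=\langle g^{cq}:g\in N\rangle$. It is normal in $\Gamma$, and $[N:\Delta]\le(cq)^h$.

All coordinates of all elements of $\Delta$ are divisible by $q$. This holds for $g^{cq}$ because the power polynomials vanish at exponent zero. It is preserved by products because $\gamma_i(gg')$ is $\gamma_i(g)+\gamma_i(g')$ plus terms of degree at least two, and $q$ divides $q^2/c$.

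Let $D$ be a small common denominator of the $\tau_i(gu)$, as polynomials in the coordinates of $g$ and $u$. Let $P$ be a small integer exceeding $|\tau_i(g')|$ for all $i$ and all $g'\in N$ that are a product of an inverse coset representative with an element of $B(t)$. Take $q=cDP$. Then
\[
\tau_i(gu)-\tau_i(g)\in P\ZZ\qquad(g\in N,\ u\in\Delta).
\]
Given an element of $H\Delta\cap B(t)$, multiply it by an inverse coset representative to obtain $g'\in H^0\Delta$. Then $\tau_i(g')\in\ZZ$ for pivots $i$. For the other $i$, we have $\tau_i(g')\in P\ZZ$, and so $\tau_i(g')=0$. Thus $g'\in H^0$.
\end{proof}

\subsection{Closing up subsets of a coset space}

\begin{lem}\label{l:carve}
Let $U$ be a finite subset of an $\FF_S$-set, let $x\in U$, and let $r\ge2$ be an integer. Suppose that the $r$-ball about $x$ has at most $|B(r)|$ points. Then there is a connected set $P\subseteq U$, containing $x$ and lying within distance $r-1$ of it, with at most $C|P|/\sqrt r$ edges between $P$ and $U\setminus P$.
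\end{lem}
\begin{proof}
Let $P_i$ be the $i$-ball about $x$ in the graph induced on $U$. Since $|P_r|\le r^C$, some $i<r$ satisfies $|P_{i+1}|\le r^{C/r}|P_i|\le(1+C'/\sqrt r)|P_i|$. Take $P=P_i$.
\end{proof}

Write $\partial P$ for the set of edges with exactly one end in $P$.

\begin{prop}\label{p:coset}
There is a constant $\kappa'$ with the following property. Let $t\ge2$ be an integer, and let $H\le\Gamma$ be generated by a subset of $B(t)$ and have at most $t$ conjugates. Then every finite $P\subseteq\Gamma/H$ satisfies
\[
\cost(P)\le C|P|/t+t^{\kappa'}|\partial P|.
\]
\end{prop}
\begin{proof}
Put $r=t^2$, and let $\Delta$ be given by Lemma \ref{l:algebra}(iv) with parameter $4t^2$. Let $Z=\Gamma/H\Delta$, so that $|Z|\le t^C$. Let $p:\Gamma/H\to Z$ be the projection.

\emph{The map $p$ is injective on every $r$-ball.} Suppose that $p(ugH)=p(vgH)$ with $u,v\in B(r)$. The normalizer of $H$ has index at most $t$, so $g=g_0g_1$ with $g_0\in B(t)$ and $g_1$ normalizing $H$. Then $g_1$ also normalizes $H\Delta$. Hence
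\[
g_0^{-1}v^{-1}ug_0\in H\Delta\cap B(4t^2)\subseteq H,
\]
and conjugating by $g_1$ gives $ugH=vgH$.

By repeated use of Lemma \ref{l:carve}, partition $Z$ into connected sets $Z_i$, each within distance $r-1$ of a point $z_i\in Z_i$. There are at most $C|Z|/t$ edges between different sets. For $y\in p^{-1}(z_i)$, the map $p$ takes the $r$-ball about $y$ bijectively onto the $r$-ball about $z_i$. So $Z_i$ lifts, with all its edges, to a copy through $y$. This copy is a connected component of $p^{-1}(Z_i)$. In particular, distinct lifts are disjoint.

Let $c(z)=|P\cap p^{-1}(z)|$. Each generator maps fibers bijectively to fibers. So the change of $c$ along an edge of $Z$ is at most the number of edges of $\partial P$ above it. As $Z$ is connected, $c(z)\ge|P|/|Z|-|\partial P|$ for every $z$. A lift that meets $P$ without lying in it contains an edge of $\partial P$. Hence $P$ contains at least
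\[
M=\max\bigl\{0,\ \lceil|P|/|Z|-2|\partial P|\rceil\bigr\}
\]
lifts of each $Z_i$. Assemble $M$ lifts of each into $M$ copies of $Z$. This changes at most $CM|Z|/t\le C|P|/t$ edges. At most $2|Z||\partial P|$ points remain, and we let $\Gamma$ fix them.
\end{proof}

\subsection{Proof of Theorem \ref{t:nil}}

Let $X$ have $n$ points and $L_E(X)\le\delta<1$. Fix an integer $\alpha$ that is large compared with $\kappa$ and $\kappa'$. For an integer $r_0\ge2$ to be chosen later, put
\[
r_{k+1}=r_k^\alpha,\qquad k^*=2\chi(\Gamma),\qquad R=r_{k^*+1}.
\]

\emph{Step 1: regular points.} Call $x$ \emph{regular} if any two words of length at most $R$ that are equal in $\Gamma$ send $x$ to the same point. For this it suffices that $s\hat gx=\widehat{sg}\,x$ for all $g\in B(R)$ and $s\in S^{\pm1}$. The growth and the Dehn function of $\Gamma$ are polynomial. So by Lemma \ref{l:area}(i), all but $R^C\delta n$ points are regular.

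For regular $x$, let $\Sigma_x=\{g\in B(R):\hat gx=x\}$, and let $H_k=\langle\Sigma_x\cap B(r_k)\rangle$ for $0\le k\le k^*$. By Lemma \ref{l:algebra}(i), every element of $H_k\cap B(r_k)$ is represented by a word of length at most $R$ that fixes $x$. Hence
\[
H_k\cap B(r_k)=\Sigma_x\cap B(r_k).
\]
By the pigeonhole principle, $\chi(H_{k-1})=\chi(H_{k+1})$ for some odd $k<k^*$. By Lemma \ref{l:algebra}(iii), $H_{k+1}$ is then generated by its elements in $B(r_k)$. These lie in $\Sigma_x$, so $H_{k+1}=H_k$. Choose such a $k=k(x)$, and put $H(x)=H_k$. Then $H(x)$ is generated by a subset of $B(r_k)$, and
\begin{equation}\label{e:stab}
H(x)\cap B(r_{k+1})=\Sigma_x\cap B(r_{k+1}).
\end{equation}
Consequently, $gH(x)\mapsto\hat gx$ identifies the ball of radius $\lfloor r_{k+1}/2\rfloor$ about the base point of $\Gamma/H(x)$ with the ball of the same radius about $x$. It preserves all edges incident with points at smaller distance.

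\emph{Step 2: most stabilizers have few conjugates.} Put $t_k=r_k^{\kappa+1}$. Call a regular point $x$ \emph{good} if $H(x)$ has at most $t_{k(x)}$ conjugates.

Fix $k$ and a subgroup $H$ with more than $t_k$ conjugates. Let $X'$ be the set of regular points with $k(x)=k$ and $H(x)=H$. The graph of the conjugation action on the class of $H$ is connected. So there are $g_1,\dots,g_{t_k}\in B(t_k)$ giving distinct conjugates $g_iHg_i^{-1}$.

We claim that the sets $\hat g_iX'$ are disjoint. Suppose that $\hat g_ix=\hat g_jx'$ with $x,x'\in X'$. For $a\in H\cap B(r_k)$, the word $\hat g_j^{-1}\hat g_i\hat a\hat g_i^{-1}\hat g_j$ fixes $x'$ and has length at most $4t_k+r_k\le r_{k+1}$. By \eqref{e:stab}, it represents an element of $H$. Thus $g_iHg_i^{-1}\le g_jHg_j^{-1}$. By symmetry these groups are equal, and $i=j$.

It follows that $|X'|\le n/t_k$. For each $k$ there are at most $r_k^\kappa$ choices of $H$, by Lemma \ref{l:algebra}(ii). Hence at most $k^*n/r_0$ regular points are not good.

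\emph{Step 3: cutting $X$ into pieces.} As long as a good point remains, choose a remaining good point $x$ with $k=k(x)$ maximal. Apply Lemma \ref{l:carve} to the set of remaining points, with $r=\lfloor r_{k+1}/2\rfloor$, and remove the resulting set $P_x$. This cuts at most $C|P_x|/\sqrt{r_{k+1}}$ edges. By Step 1, $P_x$ is a copy of a subset of $\Gamma/H(x)$ with the same number of boundary edges. Proposition \ref{p:coset} gives
\[
\cost(P_x)\le C|P_x|/r_0+t_{k(x)}^{\kappa'}|\partial P_x|.
\]
Every edge of $\partial P_x$ was cut on removing some $P_y$ with $k(y)\ge k(x)$, possibly $P_x$ itself. Each edge borders at most two pieces. Therefore
\[
\sum_xt_{k(x)}^{\kappa'}|\partial P_x|\le C\sum_y\frac{t_{k(y)}^{\kappa'}}{\sqrt{r_{k(y)+1}}}\,|P_y|\le\frac{Cn}{r_0},
\]
provided that $\alpha\ge2(\kappa+1)\kappa'+2$.

The points left at the end are not good, and each costs at most $|S|$. Since $R$ is a fixed power of $r_0$, we obtain
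\[
G_E(X)\le C\bigl(r_0^{-1}+r_0^D\delta\bigr)
\]
for a constant $D$. Taking $r_0=\lceil\delta^{-1/(D+1)}\rceil$ gives $G_E(X)=O(\delta^{1/(D+1)})$. \qed

\section{Lower bounds for abelian groups}\label{s:lower}

Let $d\ge2$. By Lemma \ref{l:area}(ii) we may use the standard equation-set of Section \ref{s:abelian}. It suffices to treat $\ZZ^d$. Indeed, we can let the torsion generators act trivially in the examples, and any action of $\ZZ^d\times\Gamma_0$ restricts to an action of $\ZZ^d$.

For integers $t\ge4$ and $1\le\ell\le t/2$, remove a cube from a torus:
\[
X_{t,\ell}=(\ZZ/t\ZZ)^d\setminus\{0,\dots,\ell-1\}^d.
\]
Let $s_i$ send $x$ to $x+e_i$ if this point has not been removed, and to $x+(\ell+1)e_i$ otherwise. Call the $d\ell^{d-1}$ edges of the second kind \emph{jumps}. The case $\ell=1$ is the example of \cite{BM}.

The permutations $s_i$ and $s_j$ commute on every $(i,j)$-coordinate plane that misses the cube. In each of the $\ell^{d-2}$ planes that meet it, $s_is_jx=s_js_ix$ except when $(x_i,x_j)$ is $(-1,-1)$, $(-1,\ell-1)$ or $(\ell-1,-1)$. Thus
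\begin{equation}\label{e:local}
L_E(X_{t,\ell})\le C\ell^{d-2}t^{-d}.
\end{equation}

\begin{lem}\label{l:lower}
Let $X=X_{t,\ell}$, and let $Y\supseteq X$ be a $\ZZ^d$-set with $|Y|<t^d$. If its action changes $k$ edges of $X$, then
\[
k+d\,|Y\setminus X|\ge|X|/t-d\ell^{d-1}.
\]
\end{lem}
\begin{proof}
Call an edge of $Y$ \emph{straight} if it is an unchanged edge of $X$ that is not a jump. At most $k+d|Y\setminus X|+d\ell^{d-1}$ edges of $Y$ are not straight.

Let $O$ be an orbit of $Y$. Since $|O|<t^d$, two vectors in $\{0,\dots,t-1\}^d$ act in the same way on $O$. Their difference $v$ fixes $O$ pointwise and is nonzero modulo $t$. For $x\in O\cap X$, follow the word $s_1^{v_1}\cdots s_d^{v_d}$ from $x$ in $Y$. This path is closed. If all its edges were straight, we would have $x+v=x$ in the torus. So it contains an edge that is not straight.

An edge labeled $s_i$ lies on at most $|v_i|<t$ of these paths. Hence $O$ contains at least $|O\cap X|/t$ edges that are not straight. Summing over the orbits proves the lemma.
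\end{proof}

\begin{proof}[Proof of the lower bounds in Theorems \ref{t:main} and \ref{t:flex}]
First take $\ell=1$ and $Y=X$. By \eqref{e:local} and Lemma \ref{l:lower},
\[
L_E(X_{t,1})=O(t^{-d}),\qquad G_E(X_{t,1})=\Omega(1/t).
\]
Next take $\ell=\lfloor t^{1-1/d}\rfloor$, with $t$ large. Then \eqref{e:local} gives
\[
L_E(X_{t,\ell})=O\bigl(t^{-(3d-2)/d}\bigr).
\]
A $\ZZ^d$-set $Y\supseteq X_{t,\ell}$ with $|Y|\ge t^d$ adds at least $\ell^d=\Omega(t^{d-1})$ points. If $|Y|<t^d$, the right side of Lemma \ref{l:lower} is $\Omega(t^{d-1})$. Hence $G_E^{\flex}(X_{t,\ell})=\Omega(1/t)$.

In both cases, given a small $\delta$, choose the least $t$ for which the stated bound on the local defect is at most $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:growth}]
The upper bound follows from Theorem \ref{t:main}, using the commutators as relations. For the lower bound, let $x$ be large and take $t=\lfloor cx\rfloor$, with $c>0$ so small that $G_E(X_{t,1})\ge d/x$. If $(\delta,R)$ is admissible for $x$, then some $w\in R$ moves at least a $\delta$-fraction of $X_{t,1}$. A relation of $\ZZ^d$ moves a point only if its path uses a jump, and there is one jump per generator. So $w$ moves at most $|w|$ points, and $|w|/\delta\ge t^d-1$.
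\end{proof}

\section{Discussion}

The two extremal examples explain the two degrees. A torus of side $t$ with one point missing costs about $t^{d-1}$ edges to repair if no point may be added. If points may be added, the worst hole is one whose volume is about $t^{d-1}$, so that filling it costs as much as cutting the torus.

The exponent in Theorem \ref{t:nil} comes from a bounded tower of polynomial estimates, and we have not tried to optimize it. It would be interesting to find the degree of the Heisenberg group, and to know whether the degree of a nilpotent group can exceed its growth degree. We also do not know whether a polycyclic group of exponential growth can be polynomially stable.

\end{document}
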